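# Global stability of flattening drops for the free-boundary incompressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Geodesics of $\mathsf{SL}(n)$ with the Hilbert–Schmidt metric are the affine motions of an incompressible ideal fluid body in vacuum. We prove that every affine motion that flattens to a pancake is globally nonlinearly stable as a solution of the full free-boundary Euler equations, in every dimension $n\ge2$. The perturbations are real analytic, with any radius of analyticity. They may carry vorticity, and no symmetry or Taylor sign condition is assumed. The perturbed drop exists for all time, never touches itself, and approaches a freely expanding curved sheet. We also show that almost every affine motion with eventually nonnegative pressure flattens, and we construct solutions with arbitrarily large prescribed asymptotic sheets.

## 1. Introduction

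Let $\mathbb B\subset\mathbb R^n$ and $\mathbb D\subset\mathbb R^{n-1}$ be the closed unit balls, and write $x=(y,z)\in\mathbb R^{n-1}\times\mathbb R$. A drop of ideal incompressible fluid in vacuum, without gravity or surface tension, is a family of orientation-preserving embeddings $\eta(t):\mathbb B\to\mathbb R^n$ satisfying
$$
\eta_{tt}+(D\eta)^{-T}\nabla p=0,\qquad \partial_t\det D\eta=0,\qquad p|_{\partial\mathbb B}=0. \tag{1}
$$
The map $\eta=A(t)x$, with $\det A=1$, is a solution exactly when $A$ is a geodesic of $\mathsf{SL}(n)$ for the Hilbert–Schmidt metric:
$$
A''=\lambda A^{-T},\qquad \lambda=\frac{\operatorname{tr}\big((A'A^{-1})^2\big)}{|A^{-1}|^2}. \tag{2}
$$
Its pressure is $p_A=\frac\lambda2(1-x\cdot x)$, so the Taylor sign condition $\partial_\nu p<0$ reads $\lambda>0$.

### Previous results

Affine motions go back to Dirichlet, Riemann and Ovsyannikov. Sideris [21] studied (2) for $n=3$ and found the asymptotics of swirling and shear flows. Roberts, Shkoller and Sideris [16] classified the case $n=2$. Rosevear, Sottile and Wong [17] studied all $n$. They proved linear stability of straight-line geodesics within the affine class and left the nonlinear question open. For linearized non-affine perturbations, see Pukhnachev [15] and the survey [2].

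For compressible gases, nonlinear stability of expanding affine motions was proved by Hadžić and Jang [10] and by Shkoller and Sideris [19]. There the gas expands in every direction, which incompressibility forbids.

Problem (1) is locally well posed in Sobolev spaces under the Taylor sign condition [11, 13]. It can be ill posed without that condition [7], and free surfaces can self-intersect in finite time [4]. Global existence theorems for water waves concern unbounded fluids that are irrotational [1, 8, 12, 23] or contain a pair of point vortices [22]. With general vorticity, long finite lifespans are known [9]. For a bounded drop, to my knowledge, only special global solutions were known, such as affine and steady ones, and no open set of data was known to give global solutions.

### Results

Let $\mathcal O_r$ be the space of real functions on $\mathbb B$ that extend to bounded holomorphic functions on
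$$\mathbb B_r=\{x\in\mathbb C^n:\operatorname{dist}(x,\mathbb B)<r\},$$
with supremum norm $|\cdot|_r$. We use the same notation for vector-valued functions. An *analytic solution* of (1) is one that is, locally in time, $C^2$ with values in some $\mathcal O_r$. Data $(\eta_0,\eta_1)$ for $(\eta,\eta_t)$ are *admissible* if the velocity $\eta_1\circ\eta_0^{-1}$ is divergence free.

A geodesic *flattens* if $A(t)/t$ converges, as $t\to+\infty$, to a matrix of rank $n-1$. The non-affine counterpart is the following.

**Definition.** An analytic solution *scatters to a sheet* if, after a rotation of $\mathbb R^n$, it has for large $t$ the form
$$
\eta(t)=t\,\xi(1/t),\qquad \xi(\tau)=\Phi(\tau)\circ\chi(\tau),\qquad
\Phi=\big(\phi(\tau,y),\ h(\tau,y)+\tau^nz\,g(\tau,y)\big), \tag{3}
$$
where, for some $\tau_0,r>0$:

- $\xi\in C^2([0,\tau_0];\mathcal O_r)$ and $\phi,h,g,\chi,\chi^{-1}\in C([0,\tau_0];\mathcal O_r)$;
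- each $\chi(\tau)$ is a diffeomorphism of $\mathbb B$, each $\phi(\tau):\mathbb D\to\mathbb R^{n-1}$ is an orientation-preserving embedding, and $g>0$.

Such a drop has diameter of order $t$ and thickness of order $t^{1-n}$. With $U=\xi(0)$ and $W=\partial_\tau\xi(0)$,
$$
\eta=tU+W+O(t^{-1}),\qquad \eta_t=U+O(t^{-2})\qquad\text{in }\mathcal O_r. \tag{4}
$$
The rescaled drop $t^{-1}\eta(t,\mathbb B)$ converges to the analytic hypersurface with boundary $U(\mathbb B)$.

**Theorem 1 (global stability).** *Let $n\ge2$, let $A$ be a flattening geodesic, and let $r>0$. There are $\delta_0,r',C>0$ such that all admissible data with*
$$\delta:=|\eta_0-A(0)x|_r+|\eta_1-A'(0)x|_r\le\delta_0$$
*launch a unique analytic solution of (1) on $[0,\infty)$. It scatters to a sheet, and for all $t\ge0$,*
$$
(1+t)^{-1}|\eta-Ax|_{r'}+|\eta_t-A'x|_{r'}+(1+t)^{n+2}|p-p_A|_{r'}\le C\delta .
$$

The hypothesis covers almost all affine motions that satisfy the Taylor sign condition.

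**Theorem 2 (flattening is generic).**

*(a) Flattening is an open condition on $(A(0),A'(0))\in T\mathsf{SL}(n)$.*

*(b) Outside a null set of initial data, every geodesic with $\lambda(t)\ge0$ for all large $t$ flattens.*

*(c) If $A'(0)A(0)^{-1}$ is symmetric (the flow is irrotational) and has exactly one negative eigenvalue, counted with multiplicity, then $A$ flattens.*

*(d) If $n\ge3$, every neighbourhood of an irrotational flattening geodesic contains a nonempty open set of flattening geodesics with $\lambda<0$ for all large $t$, and another with $\lambda>0$ for all large $t$.*

For $n=2$, unbounded geodesics are asymptotic to straight lines [16], so Theorem 1 applies to every affine motion that is unbounded as $t\to+\infty$. For $n=3$, by (c), it applies to every nonconstant irrotational affine motion in at least one time direction. It also applies to the straight-line geodesics $A(0)(I+tN)$ of [17] whenever the nilpotent matrix $N$ has the generic rank $n-1$.

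The last theorem does not require closeness to an affine motion.

**Theorem 3 (large sheets).**

*(a) Let $U=(\phi_*(y),h_*(y))$ be analytic, with $\phi_*:\mathbb D\to\mathbb R^{n-1}$ an orientation-preserving embedding. Let $W:\mathbb B\to\mathbb R^n$ be analytic, with $\partial_zW(y,z)$ tangent to $U(\mathbb D)$ at $U(y)$. Then (1) has an analytic solution on some $[T,\infty)$ that scatters to a sheet and satisfies (4).*

*(b) Let $\bar\eta$ be any solution that scatters to a sheet, and let $r>0$. For every sufficiently large $T$ there are $\delta_0,r',C>0$ such that all admissible data at time $T$ with*
$$\delta:=|\eta_0-\bar\eta(T)|_r+|\eta_1-\bar\eta_t(T)|_r\le\delta_0$$
*launch a unique analytic solution on $[T,\infty)$. It scatters to a sheet, and*
$$t^{-1}|\eta-\bar\eta|_{r'}+|\eta_t-\bar\eta_t|_{r'}+t^{n+2}|p-\bar p|_{r'}\le C\delta .$$

We prove nothing about perturbations of finite smoothness. Theorem 2(d) explains why the analytic class is natural here: arbitrarily small vorticity can destroy the sign condition on which the Sobolev theory rests.

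### Method

There are two main difficulties. A perturbation moves the drop by $\delta t$, far more than its thickness. Also, the pressure solves a Dirichlet problem on a domain of aspect ratio $\epsilon=t^{-n}$. After rescaling, the operator is essentially $\partial_z^2+\epsilon^2\Delta_y$, whose limit is characteristic along the rim of the drop.

In Section 5 we choose moving coordinates in which (1) becomes a system in $\tau=1/t$ that is regular at $\tau=0$ and loses only one derivative. Global existence then becomes a local problem. In Section 3 we measure analyticity by polynomial degree, which gives a pressure estimate that is uniform in $\epsilon$.

The change of variables $\eta=t\xi(1/t)$ is the projective transformation of gas dynamics; see Serre [18]. The compatibility of Helmholtz projections on ellipsoids with polynomial degree is known from the theory of inertial waves [3, 5]. We also use the Combes–Thomas argument [6] and a version of the Nirenberg–Nishida theorem [14].

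**Notation.** A dot denotes $\partial_\tau$. We write $\det''$ for the Hessian of the determinant and $E:H=\operatorname{tr}(EH^T)$. Piola's identity is
$$\operatorname{cof}DZ:Df=\operatorname{div}\big((\operatorname{cof}DZ)^Tf\big).$$

## 2. The affine motions

Put $B(\tau)=\tau A(1/\tau)$. Then $\dot B=A-tA'$ and $\det B=\tau^n$. Equation (2) becomes
$$
\ddot B=\mu\operatorname{cof}B,\qquad
\mu=\frac{n(n-1)\tau^{n-2}-\det''(B)[\dot B,\dot B]}{|\operatorname{cof}B|^2},\qquad \lambda=\tau^{n+2}\mu . \tag{5}
$$
This ODE is analytic wherever $\operatorname{rank}B\ge n-1$, including at $\tau=0$.

**Lemma 4.** *If $A$ flattens, then $B$ extends analytically to $\tau=0$, and $A(t)x$ scatters to a sheet.*

*Proof.* Near $\tau=0$, $B$ is bounded and $|\operatorname{cof}B|$ is bounded below. Hence
$$\big|\partial_\tau|\dot B|^2\big|=2n\tau^{n-1}|\mu|\le C(1+|\dot B|^2).$$
So $\dot B$ is bounded, and the solution of (5) extends to $\tau=0$.

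Rotate so that $B(0)$ has range $\mathbb R^{n-1}\times\{0\}$. Gram–Schmidt on the first $n-1$ rows gives $B=LR$ for small $\tau\geq0$. Here $R\in\mathsf{SO}(n)$, $L$ is lower triangular, both are continuous, and $L_{ii}>0$ for $i<n$. Then $L_{nn}=\tau^n/\prod_{i<n}L_{ii}$, so (3) holds with $\Phi=Lx$ and $\chi=Rx$. ∎

**Proof of Theorem 2.** Part (a) follows from Lemma 4 and continuous dependence for (5).

(b) Since $A':A^{-T}=0$,
$$\frac d{dt}|A-tA'|^2=-2nt\lambda .$$
If $\lambda\ge0$ for large $t$, then $\dot B$ is bounded near $0$. So $V=\lim A(t)/t$ exists, and $\det V=0$.

For $K\in\mathbb N$, let $E_K$ be the set of data for which $|A-tA'|\le K$ for $t\ge K$, $|V|\le K$, and $\operatorname{rank}V\le n-2$. It suffices to show that $E_K$ is null. For these data and $t\ge K$,
$$|A-tV|\le K,\qquad |A'-A/t|\le K/t .$$

A matrix of rank at most $n-2$ is given by a $2$-plane in its kernel and a linear map on the orthogonal complement. So the possible $V$ lie in a smooth image of a compact subset of a manifold of dimension $2(n-2)+n(n-2)=n^2-4$. Consequently $A(t)$ lies in a union of $O(t^{n^2-4})$ balls of radius $K+1$.

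Each such ball meets $\mathsf{SL}(n)$ in a set of volume $O(1)$. Indeed, at each point some component of the unit normal has modulus at least $1/n$. Where a given component is nonzero, projection along that coordinate is injective, because $\det$ is affine in each entry.

Given $A(t)$, the velocity lies in a subset of the tangent space of volume $O(t^{-(n^2-1)})$. Thus the time-$t$ image of $E_K$ has outer Liouville measure $O(t^{-3})$. The geodesic flow preserves this measure, so $E_K$ is null.

(c) The quantities $A^TA'-A'^TA$ and $|A'|$ are conserved. Thus $A'A^{-1}$ stays symmetric and nonzero, so $\lambda>0$ and $V$ exists as in (b). For $x\ne0$,
$$|Ax|''\ge\lambda|x|^2/|Ax|>0 .$$
By hypothesis, $|Ax|'(0)\ge0$ on a subspace of dimension $n-1$. For nonzero $x$ in that subspace, $|Ax|$ therefore grows linearly, so $Vx\neq0$. Hence $\operatorname{rank}V=n-1$.

(d) After rotations on both sides,
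$$
B(0)=\begin{pmatrix}\Lambda&0\\0&0\end{pmatrix},\qquad
\dot B(0)=\begin{pmatrix}*&\beta\\ \gamma^T&0\end{pmatrix},
$$
with $\Lambda$ positive diagonal. For $n\ge3$, (5) gives $\mu(0)=2\gamma\cdot\Lambda^{-1}\beta/\det\Lambda$.

For irrotational flow $B^T\dot B$ is symmetric, which forces $\beta=0$. Arbitrarily small changes of $\beta$ and $\gamma$ therefore give $\mu(0)$ either sign. The resulting solutions of (5) still satisfy $\det B=\tau^n$, so they define flattening geodesics close to $A$. A strict sign of $\mu(0)$ is an open condition. ∎

**Remark.** There are nonconstant bounded geodesics even in odd dimensions. Let
$$
Z=\begin{pmatrix}0&0&0\\0&0&-1\\0&1&0\end{pmatrix},\qquad
K=\begin{pmatrix}2&\sqrt2&0\\-\sqrt2&0&0\\0&0&1\end{pmatrix}.
$$
Then $Z^2K+2ZKZ+KZ^2=-2K^{-T}$, so $A=e^{tZ}Ke^{tZ}$ solves $A''=-2A^{-T}$. This is a Riemann ellipsoid without gravitation. The same equation holds for $\sqrt2$ times the planar rotation by angle $t$. Direct sums, scaled to determinant one, are closed geodesics of constant norm in every odd dimension $n\ge3$. Since exponential geodesics in odd dimensions are lines [17], this disproves both conjectures in the last section of [17].

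## 3. A pressure estimate uniform in the thickness

Let $\mathcal P_k$ be the polynomials of degree at most $k$, with $\mathcal P_{-1}=0$. Let $\pi_k$ be the orthogonal projection of $L^2(\mathbb B)$ onto $\mathcal P_k\ominus\mathcal P_{k-1}$. For $\rho>0$, define the Banach space $X_\rho$ by the norm
$$
\|f\|_\rho=\sum_{k\ge0}\omega_k\|\pi_kf\|_{L^2},\qquad \omega_k=(1+k)^ne^{\rho k}.
$$
Constants in this section are uniform for $\rho$ in compact subsets of the stated range. For $f\in\mathcal P_k$,
$$
\|f\|_{L^\infty}\le C(1+k)^n\|f\|_{L^2},\qquad \|f\|_\rho\le C\omega_k\|f\|_{L^2}. \tag{6}
$$
The first bound follows from Markov's inequality $\|\nabla f\|_{L^\infty}\le k^2\|f\|_{L^\infty}$, and the second by summing a geometric series.

We use the Bernstein–Walsh–Siciak theorem for the ball [20]:

- For each $r>0$ there is $\gamma>0$ such that every $f\in\mathcal O_r$ has distance $O(e^{-\gamma k})$ from $\mathcal P_k$ in $L^\infty(\mathbb B)$.
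- For each $\gamma>0$ there is $r>0$ such that $|f|_r\le e^{\gamma k}\|f\|_{L^\infty}$ for all $k$ and all $f\in\mathcal P_k$.

By (6) and the closed graph theorem, each $\mathcal O_r$ therefore embeds continuously in some $X_\rho$, and each $X_\rho$ in some $\mathcal O_r$.

With $\ell=\sqrt{1-|y|^2}$, define
$$
\mathcal Af=\frac1{2\ell}\int_{-\ell}^{\ell}f(y,s)\,ds,\qquad
\mathcal If=\int_{-\ell}^z(f-\mathcal Af)(y,s)\,ds,\qquad
\mathcal Jf=\int_0^zf(y,s)\,ds .
$$
Note that $\mathcal If$ vanishes on $\partial\mathbb B$.

**Lemma 5.** *The operators $\mathcal A,\mathcal I,\mathcal J$ are bounded on $X_\rho$. Moreover, for $0<\rho'<\rho$,*
$$\|fg\|_\rho\le C\|f\|_\rho\|g\|_\rho,\qquad \|\nabla f\|_{\rho'}\le\frac C{\rho-\rho'}\|f\|_\rho .$$

*Proof.* The three operators are bounded on $L^2$. They commute with multiplication by functions of $y$, and
$$
(j+1)\,(\mathcal Az^j,\ \mathcal Iz^j)=
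\begin{cases}(\ell^j,\ z^{j+1}-z\ell^j),&j\text{ even},\\ (0,\ z^{j+1}-\ell^{j+1}),&j\text{ odd}.\end{cases}
$$
Only even powers of $\ell$ occur. So all three map $\mathcal P_k$ into $\mathcal P_{k+1}$, and (6) gives boundedness on $X_\rho$.

For $j\le k$, (6) gives
$$\|\pi_jf\,\pi_kg\|_\rho\le C\omega_{j+k}(1+j)^n\|\pi_jf\|_{L^2}\|\pi_kg\|_{L^2}.$$
Since $\omega_{j+k}(1+j)^n\le2^n\omega_j\omega_k$, summation and symmetry prove the product estimate.

Now let $f=\pi_kf$. As $x\cdot\nabla f-kf\in\mathcal P_{k-1}$,
$$\int_{\partial\mathbb B}f^2=\int_{\mathbb B}\operatorname{div}(xf^2)=(n+2k)\|f\|_{L^2}^2 .$$
If $g=\pi_jg$ with $j<k$, then $f\perp\partial_ig$, so $\int_{\mathbb B}g\,\partial_if=\int_{\partial\mathbb B}fgx_i$. Hence $\|\pi_j\partial_if\|_{L^2}\le(n+2k)\|f\|_{L^2}$. Summing over $j<k$,
$$\|\partial_if\|_{\rho'}\le C(1+k)e^{-(\rho-\rho')k}\|f\|_\rho\le\frac{C}{\rho-\rho'}\|f\|_\rho .$$
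The general case follows by summing over $k$. ∎

Write $\nabla_\epsilon=(\epsilon\nabla_y,\partial_z)$. The next estimate loses no radius of analyticity and includes $\epsilon=0$.

**Proposition 6.** *Let $a_0$ be an analytic field of positive definite symmetric matrices on $\mathbb B$. There is $\rho_*>0$ such that for $0<\rho<\rho_*$ there are $c,C>0$ with the following property. If $\epsilon\in[0,1]$, $\|a-a_0\|_\rho\le c$ and $f_0,f_1\in X_\rho$, then*
$$\nabla_\epsilon\cdot(a\nabla_\epsilon P)=f_0+\nabla_\epsilon\cdot f_1,\qquad P|_{\partial\mathbb B}=0$$
*has a unique smooth solution, and*
$$\|P\|_\rho+\|\nabla_\epsilon P\|_\rho\le C(\|f_0\|_\rho+\|f_1\|_\rho).$$
*The operator $(f_0,f_1)\mapsto(P,\nabla_\epsilon P)$ on $X_\rho$ is strongly continuous in $\epsilon$, and Lipschitz in $a$ uniformly in $\epsilon$. For constant matrices $a_0$ one may take $\rho_*=\infty$, with $c,C$ locally uniform in $a_0$.*

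*Proof.* Since $f_0=\nabla_\epsilon\cdot(e_n\mathcal Jf_0)$, we may assume $f_0=0$. After multiplying by a constant, we may assume $2\kappa I\le a_0\le I$ with $\kappa>0$. For small $c$ the matrix $a$ is coercive. Integration by parts then shows that a solution of the homogeneous problem has $\partial_zP=0$, so $P=0$. This proves uniqueness.

*Step 1: the projection.* Let $\Pi_\epsilon$ be the $L^2$-orthogonal projection onto the closure of
$$\{\nabla_\epsilon((1-|x|^2)f): f\text{ a polynomial}\}.$$
By uniqueness, $f\mapsto\nabla_\epsilon\cdot\nabla_\epsilon((1-|x|^2)f)$ is an injective map of $\mathcal P_{k-1}$ to itself, hence bijective. So for each vector field $Y$ of degree at most $k$ there is $P\in(1-|x|^2)\mathcal P_{k-1}$ with $\nabla_\epsilon\cdot(Y-\nabla_\epsilon P)=0$. Integration by parts gives $\Pi_\epsilon Y=\nabla_\epsilon P$.

Thus $\Pi_\epsilon$ preserves the fields of degree at most $k$, and on them it depends continuously on $\epsilon\in[0,1]$. Being self-adjoint, it commutes with every $\pi_k$. It therefore has norm at most one on every $X_\rho$, and is strongly continuous in $\epsilon$ there.

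If $Y=\Pi_\epsilon Y\in X_\rho$, then $Y=\nabla_\epsilon P$ with $P=\mathcal IY_n$. Indeed, this holds for each $\pi_kY$, and the sum converges by Lemma 5. It therefore suffices to solve
$$
Y=KY+\Pi_\epsilon\big(f_1-(a-a_0)Y\big),\qquad K=\Pi_\epsilon(I-a_0), \tag{7}
$$
because (7) implies $Y=\Pi_\epsilon Y$ and $\Pi_\epsilon(aY-f_1)=0$, and the latter gives $\nabla_\epsilon\cdot(aY-f_1)=0$.

*Step 2: inverting $I-K$.* On $L^2$ we have $\|K\|\le1-2\kappa$. If $a_0$ is constant, $K$ commutes with every $\pi_k$ and has the same bound on every $X_\rho$.

In general, $\pi_jf\pi_k=0$ for any polynomial multiplier $f$ of degree less than $|j-k|$. Polynomial approximation of $a_0$ gives
$$\|\pi_jK\pi_k\|\le Ce^{-\gamma|j-k|},$$
with $C,\gamma>0$ independent of $\epsilon$. Let $K_s=\sum_{j,k}e^{s(j-k)}\pi_jK\pi_k$. If $\rho_*$ is small and $|s|\le\rho_*$, then on $L^2$
$$\|K_s-K\|\le C\sum_{l\in\mathbb Z}|e^{sl}-1|e^{-\gamma|l|}\le\kappa .$$
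Since $\pi_jK_s^m\pi_k=e^{s(j-k)}\pi_jK^m\pi_k$, we obtain
$$\|\pi_jK^m\pi_k\|\le(1-\kappa)^me^{-\rho_*|j-k|}.$$
Also $\omega_j/\omega_k\le(1+|j-k|)^ne^{\rho|j-k|}$. Hence $K^m$ has norm at most $C(1-\kappa)^m$ on $X_\rho$ for $\rho<\rho_*$.

In both cases $\sum_mK^m$ converges on $X_\rho$, uniformly in $\epsilon$. For small $c$, a second Neumann series solves (7). The dependence on $a$ and $\epsilon$ follows from these uniformly convergent series. ∎

## 4. Uniqueness and bounded time intervals

We need the following form of the abstract Cauchy–Kovalevskaya theorem. It holds equally if some components of the unknown are required to be independent of $z$.

**Lemma 7.** *Let $0<\rho_1<\rho_0$, $\sigma=\rho_0-\rho_1$, and let $I\ni t_0$ be a compact interval. Suppose that for $\rho_1\le\rho'<\rho\le\rho_0$ the map $F:I\times\{\|v\|_\rho\le R\}\to X_{\rho'}$ is continuous and*
$$\|F(t,v)-F(t,\tilde v)\|_{\rho'}\le\frac L{\rho-\rho'}\|v-\tilde v\|_\rho .$$
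*Assume*
$$64L|I|\le\sigma,\qquad m:=\|v_0\|_{\rho_0}+|I|\sup_t\|F(t,0)\|_{\rho_0}\le R/8 .$$
*Then $\partial_tv=F(t,v)$, $v(t_0)=v_0$, has a solution $v\in C^1(I;X_{\rho_1})$ with $\|v\|_{\rho_1}\le8m$. The solutions constructed from two such data satisfy $\|v-\tilde v\|_{\rho_1}\le3\|v_0-\tilde v_0\|_{\rho_0}$. There is at most one solution in $C(I;X_{\rho_0})$ of norm at most $R$.*

*Proof.* Take $t_0=0$. Put
$$d_s(t,\rho)=s-\rho-16L|t|,\qquad Q_s=\{(t,\rho)\in I\times[\rho_1,\rho_0]:d_s>0\},\qquad [v]_s=\sup_{Q_s}d_s\|v(t)\|_\rho .$$
Let $\mathcal Tv=v_0+\int_0^tF(t',v)\,dt'$. Suppose $v$ and $\tilde v$ have norm at most $R$ on $Q_s$, where $s\le\rho_0$. Using the hypothesis at time $t'$ with upper radius $\rho+d_s(t',\rho)/2$, we get
$$
\|(\mathcal Tv-\mathcal T\tilde v)(t)\|_\rho\le\int_0^{|t|}\frac{4L[v-\tilde v]_s}{d_s(t',\rho)^2}\,dt'\le\frac{[v-\tilde v]_s}{4d_s(t,\rho)} . \tag{8}
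$$

Set $v^0=0$, $v^{j+1}=\mathcal Tv^j$ and $s_j=\rho_0-\frac\sigma2(1-2^{-j})$. We claim that $[v^{j+1}-v^j]_{s_j}\le4^{-j}\sigma m$. This holds for $j=0$. Suppose it holds for all $i\le j$. On $Q_{s_{i+1}}$ we have $d_{s_i}\ge2^{-i}\sigma/4$, so $\|v^{i+1}-v^i\|_\rho\le4\cdot2^{-i}m$ there. Thus $v^j$ and $v^{j+1}$ have norm at most $8m\le R$ on $Q_{s_{j+1}}$, and (8) gives the claim for $j+1$.

The iterates therefore converge uniformly on $Q_{s_\infty}$, where $s_\infty=\rho_0-\sigma/2$. This set contains $I\times[\rho_1,\rho_1+\sigma/4)$, which proves existence. For two data, (8) gives
$$\tfrac34[v-\tilde v]_{s_\infty}\le\tfrac\sigma2\|v_0-\tilde v_0\|_{\rho_0}.$$
This proves the Lipschitz bound and uniqueness. ∎

By Piola's identity,
$$\partial_t^2\det D\eta=\operatorname{div}\big((\operatorname{cof}D\eta)^T\eta_{tt}\big)+\det{}''(D\eta)[D\eta_t,D\eta_t].$$
For admissible data, (1) is therefore equivalent to
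$$
\eta_{tt}=-(D\eta)^{-T}\nabla p,\qquad
\operatorname{div}\big(a(D\eta)\nabla p\big)=\det{}''(D\eta)[D\eta_t,D\eta_t],\qquad p|_{\partial\mathbb B}=0, \tag{9}
$$
where $a(M)=(\det M)M^{-1}M^{-T}$.

**Analytic solutions are unique.** Suppose two of them have the same data at $t_0$. Apply Proposition 6 with $\epsilon=1$ and $a_0=a(D\eta(t_0))$. For small $\rho$, (9) expresses $\eta_{tt}$ as a Lipschitz function on $X_\rho$ of $(D\eta,D\eta_t)$ near its initial value. So the deviation of $(D\eta,D\eta_t)$ from that value solves an equation covered by Lemma 7. The solutions agree near $t_0$, and hence everywhere by continuation.

In the next proposition it is essential that the final radius does not depend on $T$.

**Proposition 8.** *Let $A$ be any geodesic and let $\rho,T>0$. There are $\delta_0,C>0$ such that all admissible data with*
$$\delta:=\|\eta_0-A(0)x\|_{3\rho}+\|\eta_1-A'(0)x\|_{3\rho}\le\delta_0$$
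*launch a solution $\eta\in C^2([0,T];X_\rho)$ of (1), with*
$$\|\eta-Ax\|_\rho+\|\eta_t-A'x\|_\rho+\|p-p_A\|_\rho\le C\delta .$$

*Proof.* Write $\eta=Ax+\zeta$, $E=D\zeta$, $u=\zeta_t$ and $H=Du$. The source in (9) equals
$$\det{}''(A+E)[A',A']+2\det{}''(A)[A',Du]+\mathcal Q(t,E,H),$$
where $\mathcal Q$ is a polynomial in $(E,H)$ with no terms of degree below two. The middle term has the form $\operatorname{div}(S(t)u)$ for a matrix $S(t)$.

Use this divergence form, and regard $E,u,H$ as independent unknowns. Proposition 6, with $\epsilon=1$ and the constant matrices $a_0=a(A(t))$, defines $p$ and
$$G(t,E,u,H)=-(A+E)^{-T}\nabla p-A''x .$$
We have $G(t,0)=0$. Let $s\in[\rho,2\rho]$ and let $\alpha$ be small. On the set where $E,u,H$ have $X_s$-norm at most $\alpha$, differences satisfy
$$\|G-\tilde G\|_s\le K\big(\|E-\tilde E\|_s+\|u-\tilde u\|_s+\alpha\|H-\tilde H\|_s\big),$$
with $K$ independent of $\alpha$.

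The unknown $v=(E,u,\alpha H)$ must solve $\partial_tv=F(t,v):=(H,G,\alpha DG)$. On the ball of radius $R=\alpha^2$, for $\rho\le s'<s\le2\rho$,
$$\|F(t,v)-F(t,\tilde v)\|_{s'}\le K'\Big(\frac1\alpha+\frac\alpha{s-s'}\Big)\|v-\tilde v\|_s ,$$
with $K'$ independent of $\alpha$.

Divide both $[0,T]$ and $[\rho,2\rho]$ into $N$ equal parts. On each interval of radii, the Lipschitz hypothesis of Lemma 7 holds with $L=K'(\alpha+\rho/(N\alpha))$. Choose $\alpha$ small, and then $N$ large, so that $64LT\le\rho$. For small $\delta$, we can apply Lemma 7 $N$ times, lowering the radius by $\rho/N$ each time. This gives a solution on $[0,T]$ with
$$\|v\|_\rho\le8^N\|v(0)\|_{2\rho}\le C\delta .$$

Set $\zeta=\zeta(0)+\int_0^tu$. The equations preserve $H=Du$, and then $E=D\zeta$. So $\eta$ solves (9). It is $C^1$-close to $Ax$, hence an embedding. ∎

## 5. The Euler equations at infinite time

Put $\tau=1/t$, $\epsilon=\tau^n$, $\eta=t\xi$ and $p=\tau^{n+2}q$. Then $\eta_t=\xi-\tau\dot\xi$ and $\eta_{tt}=\tau^3\ddot\xi$. Problem (1) becomes
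$$
\ddot\xi+\epsilon(D\xi)^{-T}\nabla q=0,\qquad \partial_\tau(\epsilon^{-1}\det D\xi)=0,\qquad q|_{\partial\mathbb B}=0. \tag{10}
$$

A *state* is an analytic tuple $u=(\phi(y),h(y),g(y),w(y,z))$. Here $\phi:\mathbb D\to\mathbb R^{n-1}$ is an orientation-preserving embedding, $g>0$, and $w=(\hat w,w_n)$ takes values in $\mathbb R^{n-1}\times\mathbb R$. The field $w$ will be $\dot\xi\circ\chi^{-1}$. Define $\Phi$ as in (3), and set
$$
M=\begin{pmatrix}D\phi&0\\(\nabla_yh+\epsilon z\nabla_yg)^T&g\end{pmatrix},\qquad J=\det M=g\det D\phi .
$$
The matrix $M$ is invertible even at $\tau=0$, and
$$
D\Phi=M\operatorname{diag}(I,\epsilon),\qquad \det D\Phi=\epsilon J,\qquad \operatorname{cof}D\Phi=JM^{-T}\operatorname{diag}(\epsilon I,1). \tag{11}
$$

The velocity of the particles relative to the coordinates will be
$$b=(\hat b,b_n)=J^{-1}(\partial_z\Psi,\,-\operatorname{div}_y\Psi),\qquad \Psi=J(D\phi)^{-1}\mathcal I\hat w .$$
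Clearly $\operatorname{div}(Jb)=0$. Moreover $Jb\cdot x=\sum_i(y_i\partial_z-z\partial_{y_i})\Psi_i$. These derivatives are tangent to $\partial\mathbb B$, where $\Psi=0$, so $b$ is tangent to $\partial\mathbb B$. Piola's identity for $\phi$ removes the second derivatives of $\phi$ from $b$:
$$
\hat b=(D\phi)^{-1}(\hat w-\mathcal A\hat w),\qquad
b_n=-g^{-1}\operatorname{tr}\big((D\phi)^{-1}D_y(g\,\mathcal I\hat w)\big). \tag{12}
$$

Consider the system
$$
\begin{aligned}
\dot\phi&=\mathcal A\hat w, &\qquad \dot g&=-g\operatorname{tr}\big((D\phi)^{-1}D_y\mathcal A\hat w\big),\\
\dot h&=\mathcal A\big(w_n-\epsilon\,b\cdot\nabla(zg)\big), &\qquad \dot w&=-b\cdot\nabla w-M^{-T}\nabla_\epsilon P,
\end{aligned} \tag{13}
$$
where $P$ is defined by
$$
\nabla_\epsilon\cdot\big(a(M)\nabla_\epsilon P\big)=\det{}''(D\Phi)[Dw,Dw]-\ddot\epsilon J,\qquad P|_{\partial\mathbb B}=0. \tag{14}
$$
No negative power of $\tau$ occurs.

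**Proposition 9.** *Let $u_*\in\mathcal O_r$ be a state. There are $\tau_*,\delta_*,r'>0$ such that, for every $\tau_0\in[0,\tau_*]$ and every state $u_0$ with $|u_0-u_*|_r\le\delta_*$, system (13) has a state-valued solution $u\in C^1([0,\tau_*];\mathcal O_{r'})$ with $u(\tau_0)=u_0$. The map $u_0\mapsto(u,b,P)$ is bounded and Lipschitz into $C([0,\tau_*];\mathcal O_{r'})$.*

*Proof.* Let $a_0$ be the value of $a(M)$ at $u=u_*$, $\tau=0$. Choose $\rho$ so small that $\mathcal O_r\subset X_{4\rho}$, that $(D\phi_*)^{-1}$ and $1/g_*$ lie in $X_{4\rho}$, and that $4\rho<\rho_*$ in Proposition 6. Define the fixed linear operator
$$\mathcal Lu=(u,\ Du,\ D\mathcal A\hat w,\ D\mathcal I\hat w).$$
By Lemma 5, $\|\mathcal Lu\|_{s'}\le C\|u\|_s/(s-s')$ for $\rho\le s'<s\le4\rho$.

By (12), system (13) has the form $\dot u=G(\tau,\mathcal Lu)$. The map $G$ is built only from sums, products, the inverses of $g$ and $D\phi$, the operators $\mathcal A$ and $\mathcal I$, and the solution operator of Proposition 6.

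Regard the entries of $\mathcal Lu$ as independent unknowns. Require those standing for $\phi,h,g$, their derivatives, and $D\mathcal A\hat w$ to be independent of $z$. Then the $\phi,h,g$ components of $G$ are also independent of $z$. By Lemma 5, Neumann series and Proposition 6, there are $R,\tau_1>0$ such that
$$(\tau,v)\mapsto G(\tau,\mathcal Lu_*+v)$$
is bounded, continuous, and Lipschitz in $v$, from $[0,\tau_1]\times\{\|v\|_s\le R\}$ to $X_s$. This is uniform for $s\in[\rho,3\rho]$, and the same holds for $b$ and $P$.

For small $\tau_*$ and $\delta_*$, Lemma 7 with $\rho_1=\rho$ and $\rho_0=2\rho$ therefore solves
$$\dot v=\mathcal LG(\tau,\mathcal Lu_*+v),\qquad v(\tau_0)=\mathcal L(u_0-u_*)$$
on $[0,\tau_*]$. Set $u=u_0+\int_{\tau_0}^\tau G$. Then $\mathcal Lu=\mathcal Lu_*+v$, so $u$ solves (13). Since $\|v\|_\rho\le C(\tau_*+\delta_*)$, the tuple $u(\tau)$ remains a state if these numbers are small. Lipschitz dependence follows from Lemma 7. Finally choose $r'$ with $X_\rho\subset\mathcal O_{r'}$. ∎

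We now return to particle coordinates. We use a standard consequence of Cauchy's estimates and Grönwall's inequality. Analytic self-maps of $\mathbb B$, and finite-time flows of analytic fields tangent to $\partial\mathbb B$, send $\mathbb B_s$ into $\mathbb B_{Cs}$ for small $s$. Hence such compositions and flows are bounded and Lipschitz operations from bounded subsets of $\mathcal O_r$ to some $\mathcal O_{r'}$.

**Proposition 10.** *Let $u$ be as in Proposition 9. Suppose that*
$$\Gamma:=\operatorname{cof}D\Phi:Dw-\dot\epsilon J$$
*vanishes at $\tau_0$. Let $\chi_0$ be an orientation-preserving analytic diffeomorphism of $\mathbb B$, and solve $\dot\chi=b\circ\chi$ with $\chi(\tau_0)=\chi_0$. Then $\xi=\Phi\circ\chi$ satisfies $\dot\xi=w\circ\chi$ and solves (10) on $(0,\tau_*]$, with $q=P\circ\chi$. The corresponding solution of (1) scatters to a sheet.*

*Proof.* Write $\mathcal D=\partial_\tau+b\cdot\nabla$ and $\mathcal D^*f=\partial_\tau f+\operatorname{div}(bf)$. The equations for $\phi$ and $g$ give $\dot J=0$, so $\mathcal D^*J=0$.

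By (12) and (13), the first $n-1$ components of $\mathcal D\Phi$ are $\dot\phi+D\phi\,\hat b=\hat w$. Hence $w-\mathcal D\Phi=\psi\,e_n$, where
$$\psi=w_n-\dot h-\hat b\cdot\nabla_yh-z\,\partial_\tau(\epsilon g)-\epsilon\,b\cdot\nabla(zg).$$
Since $\mathcal A\hat b=0$ and $\mathcal Az=0$, the equation for $h$ says that $\mathcal A\psi=0$. We show that $\psi=0$.

For any smooth map $Z$, Jacobi's formula and Piola's identity give
$$
\mathcal D^*\det DZ=\operatorname{cof}DZ:D(\mathcal DZ). \tag{15}
$$
Taking $Z=\Phi$ yields $\dot\epsilon J=\operatorname{cof}D\Phi:D(\mathcal D\Phi)$. The last row of $\operatorname{cof}D\Phi$ is $(0,\det D\phi)$. Therefore $\Gamma=(\det D\phi)\,\partial_z\psi$, and so
$$
\psi=(1-\mathcal A)\mathcal J\big(\Gamma/\det D\phi\big). \tag{16}
$$

Next take $Z=\Phi+sw$ in (15) and differentiate at $s=0$. This gives
$$\mathcal D^*\Gamma=\operatorname{cof}D\Phi:D(\mathcal Dw)+\det{}''(D\Phi)[Dw,D(\mathcal D\Phi)]-\ddot\epsilon J .$$
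By (11), (13) and Piola's identity, the first term on the right is $-\nabla_\epsilon\cdot(a(M)\nabla_\epsilon P)$. Using (14), we obtain
$$
\dot\Gamma=-\operatorname{div}(b\Gamma)-\det{}''(D\Phi)[Dw,\ e_n\otimes\nabla\psi]. \tag{17}
$$
By (16) and Lemma 5, this is a homogeneous linear equation for $\Gamma$ that satisfies the Lipschitz hypothesis of Lemma 7 at small radii. Uniqueness on successive short intervals gives $\Gamma\equiv0$. Thus $\psi\equiv0$ and $w=\mathcal D\Phi$.

It follows that $\dot\xi=w\circ\chi$ and $\ddot\xi=-(M^{-T}\nabla_\epsilon P)\circ\chi$. In particular $\xi$ is $C^2$ up to $\tau=0$ with values in some $\mathcal O_r$. For $\tau>0$, (11) gives $M^{-T}\nabla_\epsilon P=\epsilon(D\Phi)^{-T}\nabla P$, and the chain rule gives the first equation of (10). The quantity $\epsilon^{-1}\det D\xi=(J\circ\chi)\det D\chi$ is constant in $\tau$, because $\mathcal D^*J=0$. The boundary condition holds because $\chi$ preserves $\partial\mathbb B$.

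Finally, $\Phi$ is an embedding for $\tau>0$, since $\phi$ is an embedding and $g>0$. ∎

**Proof of Theorem 3(a).** Apply Propositions 9 and 10 with
$$\tau_0=0,\qquad u_0=u_*=(\phi_*,\,h_*,\,1/\det D\phi_*,\,W),\qquad \chi_0=\mathrm{id}.$$
Since $n\geq2$, we have $\dot\epsilon(0)=0$. The only nonzero column of $\operatorname{cof}DU$ is the last, which is normal to the sheet. So $\Gamma(0)=0$ is exactly the assumed tangency of $\partial_zW$. The resulting solution has $\xi(0)=U$ and $\dot\xi(0)=W$. ∎

## 6. Stability

It remains to put perturbed data in the form (3).

**Lemma 11.** *For each $r>0$ there are $r'\in(0,r)$ and $c,C>0$ such that every map $\theta$ with $\delta:=|\theta-\mathrm{id}|_r\le c$ factors as*
$$\theta=\Theta\circ\chi_1,\qquad \Theta=\big(\phi_1(y),\ h_1(y)+zg_1(y)\big),$$
*with $\chi_1$ a diffeomorphism of $\mathbb B$. The functions $\phi_1-y$, $h_1$, $g_1-1$ and $\chi_1^{\pm1}-\mathrm{id}$ have $\mathcal O_{r'}$-norm at most $C\delta$.*

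*Proof.* For small $\delta$, the inverse $\theta^{-1}=\mathrm{id}+O(\delta)$ is defined on $\mathbb B_{r/2}$. Using the complex bilinear dot product, set
$$f=\theta^{-1}\cdot\theta^{-1}-1=f_0+O(\delta),\qquad f_0=z^2+y\cdot y-1 .$$
Let $K_y\subset\mathbb C$ be the closed $r/4$-neighbourhood of the segment joining the two roots of $f_0(y,\cdot)$. For $y$ in a complex neighbourhood of $\mathbb D$ depending only on $r$, we have $\{y\}\times K_y\subset\mathbb B_{r/3}$. Also $|f_0|\ge r^2/16$ on $\partial K_y$.

By Rouché's theorem, $f(y,\cdot)$ has exactly two roots $z_\pm$ in $K_y$. The sums
$$z_+^j+z_-^j=\frac1{2\pi i}\oint_{\partial K_y}z^j\,\frac{\partial_zf}f\,dz,\qquad j=1,2,$$
are holomorphic in $y$, since the contour can be frozen locally. They are real for real $y$, and within $O(\delta)$ of their values for $f_0$. Hence
$$f_1:=(z-z_+)(z-z_-)=(z-m(y))^2+y\cdot y-1-k(y),$$
with $m,k$ holomorphic and $O(\delta)$. The maximum principle in $z$ gives $f/f_1=1+O(\delta)$ on $K_y$.

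Define $\Theta$ by
$$\Theta^{-1}(y,z)=\frac{(y,\ z-m(y))}{\sqrt{1+k(y)}},$$
and put $\chi_1=\Theta^{-1}\circ\theta$. Then $\Theta$ has the required form, and the bounds hold on a smaller neighbourhood depending only on $r$. Finally,
$$|\chi_1|^2-1=\frac{f_1}{1+k}\circ\theta,\qquad |x|^2-1=f\circ\theta .$$
These two functions differ by a positive factor on a fixed real neighbourhood of $\mathbb B$. So $\chi_1$ and $\chi_1^{-1}$ preserve $\mathbb B$. ∎

**Proof of Theorem 3(b).** Write $\bar\xi=\bar\Phi\circ\bar\chi$ as in (3), and let
$$\bar u(\tau)=(\bar\phi,\ \bar h,\ \bar g,\ \dot{\bar\xi}\circ\bar\chi^{-1}).$$

*Choice of radii.* Choose $r_1>0$ so that, uniformly for small $\tau\ge0$:

- $\bar u$ is continuous with values in $\mathcal O_{2r_1}$;
- $\bar\chi^{-1}(\mathbb B_{2r_1})\subset\mathbb B_r$;
- $\bar g\det D\bar\phi$ is bounded away from zero on $\mathbb B_{2r_1}$.

Let $r_2<r_1$ be the radius that Lemma 11 provides for $r_1$. Apply Proposition 9 to $u_*=\bar u(0)$ with radius $r_2$, obtaining $\tau_*$ and $\delta_*$.

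*Choice of time.* For all sufficiently large $T$, the number $\tau_0=1/T$ satisfies $\tau_0\le\tau_*$ and $|\bar u(\tau_0)-u_*|_{r_2}\le\delta_*/2$. Fix such a $T$. From now on constants may depend on $T$, but $r_1$ and $r_2$ do not.

*The data.* Put $\xi_0=\eta_0/T$ and $\xi_1=\eta_0-T\eta_1$, and evaluate barred quantities at $\tau_0$. On $\mathbb B_{2r_1}$ we have $\xi_0\circ\bar\chi^{-1}=\bar\Phi+O(\delta)$, and $\det D\bar\Phi$ is bounded away from zero. For small $\delta$, the inverse function theorem gives
$$\xi_0\circ\bar\chi^{-1}=\bar\Phi\circ\theta,\qquad |\theta-\mathrm{id}|_{r_1}\le C\delta .$$
Factor $\theta=\Theta\circ\chi_1$ by Lemma 11, and set
$$\Phi_0=\bar\Phi\circ\Theta,\qquad \chi_0=\chi_1\circ\bar\chi,\qquad w_0=\xi_1\circ\chi_0^{-1}.$$
Then $\xi_0=\Phi_0\circ\chi_0$. The map $\Phi_0$ again has the form (3), with
$$\phi_0=\bar\phi\circ\phi_1,\qquad h_0=\bar h\circ\phi_1+\tau_0^nh_1\,(\bar g\circ\phi_1),\qquad g_0=g_1\,(\bar g\circ\phi_1).$$
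For small $\delta$, the tuple $u_0=(\phi_0,h_0,g_0,w_0)$ is thus a state with $|u_0-\bar u(\tau_0)|_{r_2}\le C\delta\le\delta_*/2$.

Admissibility says that $\operatorname{tr}(D\xi_1(D\xi_0)^{-1})=n/\tau_0$. By the chain rule, $\operatorname{tr}(Dw_0(D\Phi_0)^{-1})=\dot\epsilon/\epsilon$ at $\tau_0$, which is $\Gamma(\tau_0)=0$.

*Conclusion.* Propositions 9 and 10 give a solution on $[T,\infty)$ with the prescribed data, and it scatters to a sheet. For the unperturbed data this construction returns $\bar\eta$, by uniqueness. The Lipschitz bounds for $(u,b,P)$, and hence for the flow $\chi$, give
$$|\xi-\bar\xi|_{r'}+|\dot\xi-\dot{\bar\xi}|_{r'}+|q-\bar q|_{r'}\le C\delta\qquad(0<\tau\le\tau_0)$$
for some $r'>0$. Since $\eta=t\xi$, $\eta_t=\xi-\tau\dot\xi$ and $p=t^{-n-2}q$, this is the stated estimate. ∎

**Proof of Theorem 1.** Given $r$, choose $\rho$ with $\mathcal O_r\subset X_{3\rho}$, and then $r_0$ with $X_\rho\subset\mathcal O_{r_0}$. By Lemma 4, the solution $\bar\eta=A(t)x$ scatters to a sheet. Fix a time $T$ for which Theorem 3(b) holds with radius $r_0$.

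For small $\delta$, Proposition 8 gives a solution on $[0,T]$. Its data at time $T$ are admissible and lie within $C\delta$ of those of $\bar\eta$ in $\mathcal O_{r_0}$. After decreasing $\delta_0$, Theorem 3(b) continues it to $[T,\infty)$, where it scatters to a sheet. The two pieces join in a $C^2$ manner, because (9) determines $\eta_{tt}$ from $(\eta,\eta_t)$. Their estimates combine to give the stated bound, and uniqueness was proved in Section 4. ∎
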